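\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ddbar}{i\partial\bar\partial}
\newcommand{\Cp}{\mathrm{Cap}}
\newcommand{\cp}{\mathrm{cap}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\Large\bf On the H\"older continuity of solutions to complex Monge-Amp\`ere equations: moderate measures and Markov sets}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a measure on a compact K\"ahler manifold of dimension $n$ has a H\"older continuous Monge-Amp\`ere potential if and only if it is moderate, that is, it satisfies the H\"ormander-Tian inequality with some exponent $\alpha>0$. This establishes the converse of a theorem of Dinh, Nguy\^en and Sibony. We give an equivalent condition of Frostman type, and we show that the H\"older exponent is at least a constant times $\alpha^n$, which is the optimal order. The method also shows that a compact subset of $\C^n$ satisfying Markov's inequality has a H\"older continuous extremal function, which answers a question of Ple\'sniak.
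\end{abstract}

\section{Introduction}

Yau \cite{Y} solved the complex Monge-Amp\`ere equation for smooth volume forms, and much later work asks how much regularity survives for rougher measures. Ko\l odziej showed that the solution is continuous if the measure is suitably dominated by capacity \cite{K1}, and H\"older continuous if it has an $L^p$ density with $p>1$ \cite{K3}. The exponent was improved in \cite{DDG}, and the supremum of the admissible exponents was found recently in \cite{Ar}. For densities in $L^1(\log L)^p$ with $p>n$, Guo, Phong, Tong and Wang \cite{GPTW} obtained a logarithmic modulus of continuity, and for large $p$ they deduced a diameter bound.

These estimates use two properties of the measure $\mu$. One is a uniform integrability of plurisubharmonic (psh) functions, which yields the $L^\infty$ and stability estimates. The other is a rate of convergence in $L^1(\mu)$ for the regularizations of the solution, and this is obtained from the density. We shall show that in the H\"older range the second property follows from the first. This characterizes the measures for which the solution is H\"older continuous.

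\medskip

Fix a connected compact K\"ahler manifold $(X,\omega_0)$ of dimension $n$, and a positive Borel measure $\mu$ of total mass $\int_X\omega_0^n$. The equation is
\begin{equation}\label{MA}
(\omega_0+\ddbar u)^n=\mu,\qquad u\in PSH(X,\omega_0)\cap L^\infty,\quad \sup_X u=0 .
\end{equation}
We call $\psi\in PSH(X,\omega_0)$ {\em normalized} if $\sup_X\psi=0$. The measure $\mu$ is {\em moderate} if there are $\alpha,A>0$ such that
\begin{equation}\label{mod}
\int_X e^{-\alpha\psi}\,d\mu\le A\qquad\text{for all normalized }\psi .
\end{equation}
The capacity $\Cp(E)$ of a Borel set $E$ is the supremum of $\int_E(\omega_0+\ddbar v)^n$ over all $v\in PSH(X,\omega_0)$ with $-1\le v\le0$.

Write $B_R=B(0,R)\subset\C^n$. Fix any finite family of holomorphic charts, each identified with a neighborhood of $\overline{B_4}$, whose unit balls $B_1$ cover $X$. A holomorphic function $f$ on a ball is {\em almost linear} if $|df-\ell|\le 1/2$ there, for some constant complex covector $\ell$ of norm one. A {\em plate of thickness} $\eps$ is a subset of a chart of the form
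\[
\{z\in B(a,r):\ |f(z)|\le\eps\},
\]
where $a\in B_1$, $0<r\le1$, and $f$ is almost linear on $B(a,2r)$.

\begin{theorem}\label{T1}
The following conditions are equivalent.
\begin{enumerate}
\item[(a)] The equation \eqref{MA} has a H\"older continuous solution.
\item[(b)] The measure $\mu$ is moderate.
\item[(c)] There are $c,C>0$ such that $\mu(E)\le C\exp(-c\,\Cp(E)^{-1/n})$ for all Borel sets $E$.
\item[(d)] There are $\gamma,C>0$ such that $\mu(S)\le C\eps^\gamma$ for all $\eps>0$ and all plates $S$ of thickness $\eps$.
\end{enumerate}
\end{theorem}

The implication (a)$\Rightarrow$(b) is the theorem of Dinh, Nguy\^en and Sibony \cite{DNS}, and (b)$\Rightarrow$(c) is standard. Whether (b) implies (a) is a well-known question, see \cite{DDG,DGZ}. It was known to be true for $n=1$, and for measures with radial or toric symmetry \cite{DDG}. Earlier characterizations of (a), due to Dinh and Nguy\^en \cite{DN} and to Dinh, Ko\l odziej and Nguyen \cite{DKN}, require $\mu$ to be H\"older continuous as a functional on a space of test functions. Conditions (b), (c) and (d) only bound the size of $\mu$. For $n=1$, condition (d) is the classical Frostman condition on the mass of discs.

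The proof is quantitative, and it can be refined to give the correct dependence of the H\"older exponent on $\alpha$.

\begin{theorem}\label{T2}
There is $c_0=c_0(X,\omega_0)>0$ such that, if \eqref{mod} holds with $0<\alpha\le1$, then the solution of \eqref{MA} satisfies
\[
|u(x)-u(y)|\le C\,d(x,y)^{c_0\alpha^n}\qquad\text{for all }x,y\in X.
\]
Here $d$ is the distance of $\omega_0$, and $C$ depends only on $X,\omega_0,\alpha,A$.
\end{theorem}

An example in Section \ref{S4} shows that the power $\alpha^n$ cannot be improved.

\medskip

The same method applies to the homogeneous equation. Let $\LL$ be the Lelong class, consisting of the psh functions $\psi\not\equiv-\infty$ on $\C^n$ with $\psi\le\log^+|z|+O(1)$. The extremal function of a compact set $K\subset\C^n$ is
\[
V_K=\sup\{\psi\in\LL:\ \psi\le0\text{ on }K\}.
\]
When it is continuous, it solves $(\ddbar V_K)^n=0$ outside $K$. One says that $K$ satisfies {\em Markov's inequality} with exponent $s\ge1$ if, for some constant $M$,
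\begin{equation}\label{markov}
\sup_K|dP|\le M(\deg P)^s\sup_K|P|\qquad\text{for all }P\in\C[z_1,\dots,z_n].
\end{equation}
By the Cauchy estimates, this holds if $V_K$ is H\"older continuous with exponent $1/s$. Ple\'sniak asked whether Markov's inequality implies H\"older continuity, see \cite{P,BB}.

\begin{theorem}\label{T3}
If a nonempty compact set $K\subset\C^n$ satisfies \eqref{markov}, then $V_K$ is finite and
\[
|V_K(z)-V_K(w)|\le C\,\delta^{1/s}|\log\delta|^{1-1/s}\qquad\text{whenever }|z-w|\le\delta\le 1/2,
\]
where $C$ depends only on $n,s,M$ and the diameter of $K$. In particular, $K$ satisfies Markov's inequality with some exponent if and only if $V_K$ is H\"older continuous.
\end{theorem}

It was known that Markov sets in $\C$ are not polar \cite{B}, that Markov sets in $\mathbb R$ have continuous extremal functions \cite{BE}, and that H\"older continuity is equivalent to a stronger inequality involving derivatives of all orders \cite{BB}. To our knowledge Theorem \ref{T3} is new even for $n=1$, and for $n\ge2$ it was not known that Markov sets are non-pluripolar.

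\medskip

The common idea is to estimate the growth of a psh function between two consecutive scales $r/e$ and $r$ by using polynomials whose degree is a small power of $1/r$, and then to sum over the scales. Several ingredients are borrowed. The passage to polynomials is Demailly's use of the Ohsawa-Takegoshi theorem \cite{D1}, and Lemma \ref{siu} is a version at finite scale of his proof of Siu's theorem. Cutting a hypersurface into small pieces to gain in an auxiliary estimate is in the spirit of Josefson \cite{J} and of Bombieri and Pila \cite{BP}. The final passage from an integral estimate to H\"older continuity is the argument of \cite{DDG}, which is also used in \cite{GPTW}. Applications to distance functions and to singular measures are given in Section \ref{S6}.

\medskip

\noindent{\em Convention:} the positive constants $c,C$ may change from line to line. They depend only on $(X,\omega_0)$, the charts, and the constants in the hypothesis being used. They never depend on the psh function, the polynomial, its degree or the scale under consideration.

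\section{Preliminaries}

We write $N_\delta(Z)$ for the open $\delta$-neighborhood of $Z\subset\C^n$, and $Z_P$ for the zero set of a polynomial $P$. In each chart we fix a potential $g$ of $\omega_0$ which is smooth on $\overline{B_4}$. For $\psi\in\LL$ put
\[
\psi_r(x)=\max_{\overline{B(x,r)}}\psi .
\]
This is a convex function of $\log r$ with slope in $[0,1]$, and it decreases to $\psi(x)$ as $r\to0$.

We use the Ohsawa-Takegoshi theorem in the following form, which allows unbounded domains \cite{O}.

\begin{lemma}\label{OT}
Let $\varphi$ be psh on a pseudoconvex domain $D\subset\C^n$, and let $y\in D$ satisfy $\varphi(y)>-\infty$. Then there is a holomorphic function $f$ on $D$ with
\[
f(y)=e^{\varphi(y)},\qquad \int_D|f|^2e^{-2\varphi}(1+|z-y|^2)^{-n-1}dV\le C(n).
\]
\end{lemma}

Suppose that $D=\C^n$ and $\varphi=k\psi$, where $\psi\in\LL$ and $k$ is a positive integer. Then an entire function for which this integral is finite is a polynomial of degree at most $k$.

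Let $\cp(E,\Omega)$ be the Bedford-Taylor capacity of $E$ relative to $\Omega$ \cite{BT}. It is a biholomorphic invariant. For concentric polydiscs of radii $r_i<R_i$ it equals $c(n)/\prod_i\log(R_i/r_i)$.

\begin{lemma}\label{cap}
The following hold with constants depending only on $(X,\omega_0)$ and the charts.
\begin{enumerate}
\item If $\Omega\subset B_4$ is open and $E\subset\Omega$, then $\Cp(E)\le C\,\cp(E,\Omega)$.
\item (\cite{K2,GZ}) If $E\subset B_1$, then $\cp(E,B_2)\le C\,\Cp(E)$.
\item (\cite{AT}) If $E\subset B_1$ is compact, then $\sup_{B_2}V_E\ge c\,\cp(E,B_2)^{-1/n}$.
\item (\cite{GZ}) If $E\subset X$ is compact and not pluripolar, there is a normalized $\psi$ such that $\psi\le 1-c\,\Cp(E)^{-1/n}$ in the interior of $E$, and on $E$ outside a pluripolar set. Every pluripolar set is contained in $\{\psi=-\infty\}$ for some normalized $\psi$.
\end{enumerate}
\end{lemma}

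Statement (1) follows from the definitions, because $v+g$ is a uniformly bounded psh function on $B_4$ for every competitor $v$.

Finally we recall Demailly's regularization \cite{D3,BD,DDG}. Let $u$ be bounded and $\omega_0$-psh. For small $\delta$, the function $\rho_\delta u(x)$ is the average of $u\circ\exp_x$ over the ball of radius $\delta$ in $T_xX$, taken against a rescaled smooth radial kernel of mass one. There are constants $K_1,K_2$, depending only on $(X,\omega_0)$ and a bound for $|u|$, with the following properties. The function $t\mapsto\rho_tu+K_1t^2$ is increasing, and tends to $u$ as $t\to0$. For $\lambda>0$, the Kiselman-Legendre transform
\begin{equation}\label{KL}
U=\inf_{0<t\le\delta}\Big\{\rho_tu+K_1t^2-K_1\delta^2-\lambda\log\frac t\delta\Big\}
\end{equation}
satisfies $\omega_0+\ddbar U\ge-K_2(\lambda+\delta)\omega_0$.

\section{Proof of Theorem \ref{T1}}

The implication (a)$\Rightarrow$(b) is proved in \cite{DNS}. If (b) holds, then $\mu$ does not charge pluripolar sets, and (c) follows from Lemma \ref{cap}(4), Chebyshev's inequality and inner regularity. It remains to prove (c)$\Rightarrow$(d)$\Rightarrow$(a).

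\begin{lemma}\label{plate}
Condition (c) implies condition (d).
\end{lemma}

\begin{proof}
Let $S=\{z\in B(a,r):|f|\le\eps\}$ be a plate. Write $\eps=s^m$, where the integer $m$ is chosen below. We may assume that $s$ is small.

Suppose first that $s\le r^2$. Fix $x\in S$, and take unitary coordinates centered at $x$ in which $\ell=dz_n$. The map
\[
w=(z_1,\dots,z_{n-1},f-f(x))
\]
satisfies $\|Dw-I\|\le1/2$ on $B(x,r)$. It is therefore injective there, and its image contains the polydisc of radius $r/(2n)$ about the origin. On $S\cap B(x,s)$ we have $|w_i|\le s$ for $i<n$, and $|w_n|\le2s^m$. Since $r\ge\sqrt s$, Lemma \ref{cap}(1) and the formula for polydiscs give
\[
\Cp(S\cap B(x,s))\le\frac{C}{m|\log s|^n}.
\]
By (c), we have $\mu(S\cap B(x,s))\le Cs^{cm^{1/n}}$, with $c$ independent of $m$. Fix $m$ so that $cm^{1/n}\ge2n+1$. The set $S$ is covered by $Cs^{-2n}$ such balls, so $\mu(S)\le Cs=C\eps^{1/m}$.

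If $s>r^2$, then $S\subset B(a,\sqrt s)$. This ball has capacity at most $C|\log s|^{-n}$, so (c) gives $\mu(S)\le Cs^c=C\eps^{c/m}$.
\end{proof}

We next pass to algebraic hypersurfaces, which may be singular. We need an estimate of the form
\begin{equation}\label{tube}
\mu(B_1\cap N_\delta(Z_P))\le Ck^b\delta^\sigma\qquad(\delta>0,\ k\ge1,\ P\ne0,\ \deg P\le k)
\end{equation}
in each chart, with $b\ge1$ and $0<\sigma\le1$. It is essential that $\sigma$ does not depend on $k$, and that the constant grows only polynomially in $k$.

\begin{lemma}\label{tubes}
Condition (d), with $\gamma\le1$, implies \eqref{tube} with $b=2^n$ and $\sigma=(\gamma/8n)^n$.
\end{lemma}

\begin{proof}
We show by induction on $j$ that \eqref{tube} holds with $b_j=2^j$ and $\sigma_j=(\gamma/8n)^j$ whenever $P$ depends only on $z_1,\dots,z_j$ in some unitary coordinates. There is nothing to prove if $P$ is constant, and this covers $j=0$. We may assume that $\delta$ is small.

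Write $z'=(z_1,\dots,z_{j-1})$. We may suppose that $P$ is square-free of degree exactly $k$. After a unitary change of the first $j$ variables and multiplication by a constant, $P$ is monic of degree $k$ in $z_j$. Choose $c_1\in[3,4]$ and $c_2\in[-4,-3]$ with $P(\cdot,c_i)\not\equiv0$, and set
\[
Q(z')=P(z',c_1)\,P(z',c_2)\,\mathrm{disc}_{z_j}P(z').
\]
Then $Q\ne0$ and $\deg Q\le2k^2$. Let $s=\delta^{\gamma/8n}$, and regard $Q$ as a polynomial on $\C^n$. By induction,
\begin{equation}\label{ind}
\mu(B_1\cap N_s(Z_Q))\le Ck^{b_j}\delta^{\sigma_j}.
\end{equation}

Put $r=\kappa s^2$, with $\kappa=\kappa(n)\le1/100$ to be chosen. Since $\delta$ is small, $\delta\le r$. Cover $B_1\setminus N_s(Z_Q)$ by at most $Cs^{-4n}$ balls $B(a,r)$ with centers in this set, and fix one of them. The polynomial $Q$ has no zero in $B(a',s)\subset\C^{j-1}$. Hence the roots of $P(z',\cdot)$ are holomorphic functions $h_1,\dots,h_k$ on this ball, and they omit the values $c_1$ and $c_2$.

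Let $x\in B(a,r)\cap N_\delta(Z_P)$, and take $y\in Z_P$ with $|x-y|<\delta$. Then $y\in B(a,2r)$, and $y_j=h_i(y')$ for some $i$. In particular $|h_i(y')|\le2$. Schottky's theorem, applied on the lines through $y'$, bounds $|h_i|$ on $B(y',s/4)$ by an absolute constant. By the Cauchy estimates, $|D^2h_i|\le C(n)s^{-2}$ on $B(a',2r)$.

The function $F_i=z_j-h_i(z')$ therefore satisfies $|dF_i(a)|\ge1$ and, for $\kappa$ small,
\[
|dF_i-dF_i(a)|\le C(n)\kappa\le1/2\qquad\text{on }B(a,2r).
\]
So $f_i=F_i/|dF_i(a)|$ is almost linear on $B(a,2r)$. Since $f_i(y)=0$, we have $|f_i(x)|\le2\delta$.

Thus $B(a,r)\cap N_\delta(Z_P)$ is covered by at most $k$ plates of thickness $2\delta$. By (d), the part of $B_1\cap N_\delta(Z_P)$ outside $N_s(Z_Q)$ has measure at most $Cks^{-4n}\delta^\gamma=Ck\delta^{\gamma/2}$. Together with \eqref{ind}, this completes the induction.
\end{proof}

The next lemma does not involve $\mu$. It says that the points where a psh function has slope larger than a multiple of $1/k$ at scale $r$ lie near one hypersurface of degree at most $k$.

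\begin{lemma}\label{siu}
There is $r_0=r_0(n)>0$ with the following property. Let $\psi\in\LL$, let $0<r\le r_0$, and let $k$ be an integer with $1\le k\le r^{-1/2}$. Then there is a polynomial $P\ne0$ of degree at most $k$ such that
\[
\Big\{x\in B_1:\ \psi_r(x)-\psi_{r/e}(x)\ge\frac{6n}k\Big\}\subset N_{3k\sqrt r}(Z_P).
\]
\end{lemma}

\begin{proof}
All constants in this proof depend only on $n$. Let $H$ be the Hilbert space of entire functions with
\[
\|P\|^2=\int_{\C^n}|P|^2e^{-2k\psi}(1+|z|^2)^{-n-1}dV<\infty .
\]
It consists of polynomials of degree at most $k$, so $D=\dim H\le(k+1)^n$.

Put $R=\sqrt r$. Cover $B_1$ by $N\le CR^{-2n}$ balls $B(a_j,R)$ with $a_j\in B_1$, and let $y_j$ be a maximum point of $\psi$ on $\overline{B(a_j,2R)}$. By Lemma \ref{OT}, evaluation at $y_j$ is a functional on $H$ of norm at least $ce^{k\psi(y_j)}$.

If $L$ is a functional of norm one on $H$ and $0<t<1$, the set $\{|L|^2<t\}$ has probability $1-(1-t)^{D-1}\le Dt$ in the unit sphere. Taking $t=1/(2ND)$, we find $P$ with $\|P\|=1$ such that, for every $j$,
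\begin{equation}\label{low}
|P(y_j)|\ge c(ND)^{-1/2}e^{k\psi(y_j)}\ge c\,r^ne^{k\psi(y_j)} .
\end{equation}
On the other hand, the mean value inequality gives
\begin{equation}\label{up}
|P(x)|\le Cr^{-n}e^{k\psi_r(x)}\qquad\text{for }x\in B_1 .
\end{equation}

Let $x$ belong to the set in the statement, and choose $j$ with $x\in B(a_j,R)$. Then $|x-y_j|\le3R$. By convexity in $\log r$,
\[
\psi(y_j)\ge\psi_R(x)\ge\psi_r(x)+\frac{6n}k\log\frac Rr=\psi_r(x)+\frac{3n}k\log\frac1r .
\]
Combining this with \eqref{low} and \eqref{up}, we get $|P(y_j)|\ge cr^{-n}|P(x)|\ge e|P(x)|$, provided $r_0$ is small.

Suppose that $P$ has no zero in $B(x,3kR)$. Factoring $P$ on a complex line through $x$ and $y_j$ then gives $|P(y_j)|\le(1+1/k)^k|P(x)|<e|P(x)|$. This is a contradiction.
\end{proof}

\begin{lemma}\label{sum}
Suppose that \eqref{tube} holds, and let $\eta=\sigma/(2b+4)$. Then in each chart
\begin{equation}\label{rate}
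\int_{B_1}(\psi_r-\psi)\,d\mu\le Cr^\eta\qquad\text{for all }\psi\in\LL,\ 0<r\le1 .
\end{equation}
\end{lemma}

\begin{proof}
Recall that $0\le\psi_r-\psi_{r/e}\le1$. For $r\le r_0$, apply Lemma \ref{siu} with $k=\lfloor r^{-\eta}\rfloor$. By \eqref{tube},
\[
\int_{B_1}(\psi_r-\psi_{r/e})\,d\mu\le\frac Ck+Ck^{b+1}r^{\sigma/2}\le Cr^\eta .
\]
For $r_0<r\le1$ the same bound is trivial. Apply it at the scales $re^{-j}$, $j\ge0$, and sum by monotone convergence.
\end{proof}

The last step follows \cite{DDG}. We include it in order to keep track of the exponent and the constants.

\begin{lemma}\label{last}
If \eqref{rate} holds in each chart, with $0<\eta\le1$, then \eqref{MA} has a solution with $\|u\|_{C^\beta}\le C$, where $\beta=\eta/(2n+1)$.
\end{lemma}

\begin{proof}
We first check (c). Let $E\subset B_1$ be compact, and let $3\le t<\sup_{B_2}V_E$. Choose $\psi\in\LL$ with $\psi\le0$ on $E$ and $\sup_{B_2}\psi\ge t$. For $x\in E$ and $r=3e^{1-t}$ we have
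\[
\psi_r(x)\ge\psi_3(x)-\log(3/r)\ge1 .
\]
So \eqref{rate} gives $\mu(E)\le Ce^{-\eta t}$. Condition (c) now follows from Lemma \ref{cap}(2),(3), by inner regularity and summation over the charts.

In particular $\mu\le C\,\Cp^2$. By \cite{K1,K2,EGZ}, the equation \eqref{MA} then has a unique solution $u$, which is continuous and satisfies $|u|\le C$.

Next we recall the stability estimate. Let $v$ be $\omega_0$-psh with $-C\le v\le0$, and put $\phi(s)=\mu(\{u<v-s\})$. The comparison principle gives
\[
t^n\,\Cp(\{u<v-s-t\})\le C\phi(s)\qquad(s,t>0),
\]
see \cite{K2,EGZ}. Hence $t^{2n}\phi(s+t)\le C\phi(s)^2$, and De Giorgi's iteration yields $\sup(v-u)\le s+C\phi(s)^{1/2n}$. Using Chebyshev's inequality and optimizing in $s$, we obtain
\begin{equation}\label{stab}
\sup_X(v-u)\le C\Big(\int_X(v-u)_+\,d\mu\Big)^{1/(2n+1)} .
\end{equation}

In a chart, suppose that $|u+g|\le M$, and take $N=6M$. Define a psh function on $\C^n$ to be $\max\{u+g,\,N\log(|z|/2)-M\}$ on $B_4$, and $N\log(|z|/2)-M$ outside $B_3$. It belongs to $N\LL$ and equals $u+g$ on $B_2$. Applying \eqref{rate} and summing over the charts, we get for small $\delta$
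\begin{equation}\label{L1}
\int_X(\rho_\delta u-u)_+\,d\mu\le C\delta^\eta .
\end{equation}

Now take $\lambda=\delta^\beta$ in \eqref{KL}. Then $u-K_1\delta^2\le U\le\rho_\delta u\le0$. For a suitable $C$, the function
\[
v=\frac{U}{1+2K_2\lambda}-C\lambda
\]
is $\omega_0$-psh and satisfies $U-C\lambda\le v\le U$. By \eqref{stab} and \eqref{L1}, we have $U-u\le C\lambda$ on $X$.

At a given point, let $t\in(0,\delta]$ attain the infimum in \eqref{KL}. Since $\rho_tu+K_1t^2\ge u$, we get $\lambda\log(\delta/t)\le C\lambda$. Thus $t\ge\theta\delta$ for a constant $\theta>0$. By monotonicity,
\[
\rho_{\theta\delta}u-u\le\rho_tu+K_1t^2-u\le U-u+K_1\delta^2\le C\lambda .
\]
It follows that $\|\rho_\delta u-u\|_{L^\infty}\le C\delta^\beta$ for all small $\delta$.

Let $\Omega$ be the modulus of continuity of $u$. Differentiating the kernel gives $|\nabla\rho_\delta u|\le C_1\Omega(\delta)/\delta$. Therefore
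\[
\Omega(\tau\delta)\le C\delta^\beta+C_1\tau\,\Omega(\delta)\qquad(0<\tau<1).
\]
Choose $\tau$ with $C_1\tau\le\tau^\beta/2$ and iterate. This gives $\Omega(\delta)\le C\delta^\beta$.
\end{proof}

Lemmas \ref{tubes}, \ref{sum} and \ref{last} show that (d) implies (a). This proves Theorem \ref{T1}.

\section{The H\"older exponent}\label{S4}

The induction in Lemma \ref{tubes} loses a factor $\gamma$ at each step. To avoid this loss we use the Yomdin-Gromov algebraic lemma, with the bounds of Binyamini and Novikov \cite[Theorem 1]{BN}. We need only the following consequence of their theorem.

\medskip

{\em There is $b=b(n)\ge1$ such that, for $m\ge1$ and $1\le\deg P\le k$, the set $Z_P\cap B_2$ is covered by the images of at most $C(n,m)k^b$ maps $\phi:(0,1)^{2n-2}\to Z_P\cap B_2$ of class $C^m$, whose derivatives up to order $m$ are bounded by $C(n,m)$.}

\medskip

\noindent{\em Proof of Theorem \ref{T2}.} By Lemmas \ref{sum} and \ref{last}, it suffices to prove \eqref{tube} with this $b$ and with $\sigma=1/m$, for an integer $m$ satisfying $n\le m\le C(X,\omega_0)\alpha^{-n}$.

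We may assume that $P$ is not constant and $\delta\le1/4$. Take a sufficiently small regular value $t_0$ of $P$. Since $P$ is an open map, the smooth hypersurface $Z=\{P=t_0\}$ satisfies
\[
B_1\cap N_\delta(Z_P)\subset N_{2\delta}(Z\cap B_2).
\]
Parametrize $Z\cap B_2$ as above. Cut each parameter cube into at most $Cs^{-(2n-2)}$ cubes of side at most $s=\delta^{1/m}$. We claim that each resulting piece $\phi(q)$ satisfies
\begin{equation}\label{piece}
\mu(N_{2\delta}(\phi(q)))\le Cs^{\alpha\nu/3},\qquad\nu=c_1m^{1/n}.
\end{equation}
Here $c_1>0$ depends only on $(X,\omega_0)$ and the charts, while $C$ may depend on $m$. Granting this, take the least $m\ge n$ with $\alpha\nu/3\ge2n-1$. Summing over the pieces gives the bound $Ck^bs=Ck^b\delta^{1/m}$, as required.

To prove \eqref{piece}, we first construct a global function with a prescribed singularity, as in Demailly's method of mass concentration \cite{D2}. Let $\xi$ be the center of $q$. Choose holomorphic coordinates $w=(w',w_n)$ centered at $\phi(\xi)$, which identify an open subset of $B_4$ with the unit polydisc and $Z$ with $\{w_n=0\}$. For $0<t<1$ let
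\[
E_t=\{|w_i|<t\ (i<n),\ |w_n|<t^m\}.
\]
By Lemma \ref{cap}(1), we have $\Cp(\overline{E_t})\le C/(m|\log t|^n)$, with $C$ independent of $m$ and of the coordinates $w$. Lemma \ref{cap}(4) then gives a normalized $\psi^{(t)}$ with $\psi^{(t)}\le1+\nu\log t$ on $E_t$, for a suitable $c_1$.

The supremum of $\psi^{(t)}+g$ over $E_\tau$ is convex in $\log\tau$ and bounded above by a constant. Hence it is at most $\nu\log\tau+C$ for $t\le\tau<1$. Taking an $L^1$ limit along a sequence $t\to0$, we obtain a normalized $\psi$ with
\begin{equation}\label{sing}
\psi+g\le\nu\log\tau+C\qquad\text{on }E_\tau,\quad0<\tau<1 .
\end{equation}

The coordinate polydisc may be arbitrarily small, so we must still show that $\psi$ is very negative near all of $\phi(q)$. Let $\lambda=(2m+n)/\nu$, and let $y\in N_{2\delta}(\phi(q))$ satisfy $\psi(y)>-\infty$. Apply Lemma \ref{OT} on $B_4$ with $\varphi=\lambda(\psi+g)$. As $\varphi\le C$, the resulting function $f$ is bounded in $C^m(B_3)$.

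By \eqref{sing}, we have $\int_{E_\tau}|f|^2dV=O(\tau^{2(2m+n)})$ as $\tau\to0$. If a monomial $w'^{J}$ occurs in the Taylor series of $f$, then by orthogonality this integral is at least a positive multiple of $\tau^{2(|J|+n-1+m)}$. Hence $|J|>m$. In other words, $f|_Z$ vanishes to order greater than $m$ at $\phi(\xi)$.

The Taylor polynomial of degree $m-1$ of $f\circ\phi$ at $\xi$ is therefore zero. Since $f\circ\phi$ is bounded in $C^m$, we get $|f\circ\phi|\le Cs^m$ on $q$. Thus
\[
e^{\lambda(\psi+g)(y)}=|f(y)|\le Cs^m+C\delta\le Cs^m .
\]
Since $m/\lambda\ge\nu/3$, we conclude that $\psi\le\frac\nu3\log s+C$ on $N_{2\delta}(\phi(q))$. Now \eqref{piece} follows from \eqref{mod}. \qed

\medskip

\noindent{\bf Example.} Let $X=\PP^n$ with $n\ge2$, and let $\omega_0=\ddbar g$ on $\C^n$, where $g=\frac12\log(1+|z|^2)$. For each integer $d\ge2$ we construct a measure which satisfies \eqref{mod} with $\alpha=c(n)/d$, and whose potential is not in $C^\beta$ for any $\beta>d^{-n}$. In this example $C$ may depend on $d$.

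Put $m=d^n$. For $(w,\zeta)\in\C^{n-1}\times\C$ let
\[
\Phi(w,\zeta)=\big((1+w_1)^d,\dots,(1+w_{n-1})^d,\ w_1+\dots+w_{n-1}+\zeta\big).
\]
This map is biholomorphic on the polydisc of some radius $2r_1<1$ about the origin. The image $Z$ of $\{\zeta=0\}$ is an irreducible hypersurface. A general line parallel to the last axis meets it in $d^{n-1}$ points, so $\deg Z\ge d^{n-1}$. For normalized $\psi$ we have $\Psi=\psi+g\in\LL$, and we set
\[
S_\psi(r,\eps)=\max\{\Psi\circ\Phi:\ |w_i|\le r,\ |\zeta|\le\eps\}.
\]
This is convex in $(\log r,\log\eps)$, with slope at most $d$ in $\log r$.

For all sufficiently small $\eps$ and all normalized $\psi$, we have $S_\psi(r_1,\eps)\ge2d^{1-n}\log\eps$. Indeed, otherwise convexity and $L^1$ compactness would give a normalized $\psi$ with $\Psi\circ\Phi\le2d^{1-n}\log|\zeta|+C$ near the origin. By Siu's theorem, the current $\omega_0+\ddbar\psi$ would then have generic Lelong number at least $2/\deg Z$ along $Z$. This is impossible for a current of degree one. Using the bound on the slope in $\log r$, we deduce that
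\[
S_\psi(r,r^m)\ge3d\log r\qquad\text{for all small }r\text{ and all normalized }\psi.
\]

Let $\nu_r$ be the image under $\Phi$ of the Haar probability measure on $\{|w_i|=r,\ |\zeta|=r^m\}$. The functions
\[
h(\xi)=d^{-1}\big(\Psi\circ\Phi(r\xi',r^m\xi_n)-S_\psi(r,r^m)\big)
\]
belong to $\LL$ and have maximum $0$ on the unit polydisc. So they lie in a compact family which depends only on $n$. The Haar measure of the unit torus is a multiple of the Monge-Amp\`ere measure of the Lipschitz function $\max_i\log^+|\xi_i|$. By \cite{DNS}, there is $c(n)\in(0,1/6]$ such that the integrals of $e^{-c(n)h}$ against it are uniformly bounded. With $\alpha=c(n)/d$, this gives $\int e^{-\alpha\psi}d\nu_r\le Cr^{-1/2}$. Hence, for $j_0$ large, the measure
\[
\mu=\mathrm{const}\cdot\sum_{j\ge j_0}2^{-j}\nu_{2^{-j}}
\]
satisfies \eqref{mod}.

Suppose that its potential $u$ is in $C^\beta$. On $\{|w_i|<2r_1,\ |\xi|<2\}$ consider the psh functions
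\[
\varphi_\eps(w,\xi)=(u+g)\circ\Phi(w,\eps\xi).
\]
We have $|\varphi_\eps-\varphi_0|\le C\eps^\beta$. Also $(\ddbar\varphi_0)^n=0$, because $\varphi_0$ depends on $n-1$ variables. Integration by parts and the Chern-Levine-Nirenberg inequality then bound the mass of $(\ddbar\varphi_\eps)^n$ on $\{|w_i|\le r_1,\ |\xi|\le1\}$ by $C\eps^\beta$. Taking $r=2^{-j}$ and $\eps=r^m$, we obtain $r\le Cr^{m\beta}$. Thus $\beta\le1/m=d^{-n}$.

\section{Proof of Theorem \ref{T3}}

Let $P$ have degree at most $k$, and let $v$ be a unit vector. Iterating \eqref{markov} gives $\sup_K|\partial_v^jP|\le(Mk^s)^j\sup_K|P|$. By Taylor's formula,
\begin{equation}\label{taylor}
|P(y)|\le\exp\big(Mk^s\,\mathrm{dist}(y,K)\big)\sup_K|P|\qquad\text{for all }y\in\C^n .
\end{equation}

Fix $\psi\in\LL$ with $\psi\le0$ on $K$, and let $m(r)$ be the maximum of $\psi$ on $\overline{N_r(K)}$. By upper semicontinuity, $\lim_{r\to0}m(r)\le0$. For $0<r\le1/4$, choose $y\in\overline{N_{2r}(K)}$ with $\psi(y)=m(2r)$.

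Lemma \ref{OT}, applied to $k\psi$ on $\C^n$, gives a polynomial $P$ of degree at most $k$ with $P(y)=e^{km(2r)}$. The mean value inequality on the balls $B(x,r)$ with $x\in K$ gives
\[
\sup_K|P|\le Cr^{-n}e^{km(r)},
\]
where $C$ depends only on $n$ and the diameter of $K$. Inserting this in \eqref{taylor} and taking logarithms, we obtain
\[
m(2r)-m(r)\le2Mk^{s-1}r+\frac{C|\log r|}k .
\]
With $k=\lceil(|\log r|/r)^{1/s}\rceil$, the right hand side is at most $Cr^{1/s}|\log r|^{1-1/s}$. Summing over $r=2^{-j}\delta$, $j\ge1$, gives
\[
m(\delta)\le C\delta^{1/s}|\log\delta|^{1-1/s}=:\Omega(\delta)\qquad(0<\delta\le1/2),
\]
with $C$ independent of $\psi$.

We conclude by B\l ocki's translation argument (see \cite{BB}). If $|h|\le\delta$, then $\psi(\cdot+h)-\Omega(\delta)$ belongs to $\LL$ and is nonpositive on $K$, so it is at most $V_K$. Taking the supremum over $\psi$, we get $V_K(z+h)\le V_K(z)+\Omega(\delta)$ for all $z$. Since $V_K=0$ on $K$, this shows that $V_K$ is finite and has the stated modulus of continuity. \qed

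\section{Geometric applications}\label{S6}

Combined with an argument of Y. Li \cite{Li}, Theorem \ref{T2} controls the distance function of a K\"ahler metric by the constants in \eqref{mod} alone. No bound on a norm of the volume density is assumed.

\begin{corollary}
Let $\omega=\omega_0+\ddbar u$ be a smooth K\"ahler metric such that $\mu=\omega^n$ satisfies \eqref{mod} with $\alpha\le1$. Then
\[
d_\omega(x,y)\le C\,d(x,y)^{c_0\alpha^n/2},\qquad C=C(X,\omega_0,\alpha,A).
\]
\end{corollary}

\begin{proof}
Let $\beta=c_0\alpha^n$ and $f=d_\omega(x,\cdot)$. Then $|\nabla f|_{\omega_0}^2\le C\,\mathrm{tr}_{\omega_0}\omega$ almost everywhere. Integrate by parts against a cut-off function and use Theorem \ref{T2}. This bounds the integral of $\mathrm{tr}_{\omega_0}\omega$ over any $\omega_0$-ball of small radius $r$ by $Cr^{2n-2+\beta}$. Morrey's lemma then bounds the $C^{\beta/2}$ seminorm of $f$.
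\end{proof}

Condition (d) can often be checked by looking only at hyperplanes.

\begin{corollary}\label{decay}
Suppose that there are $\kappa,C>0$ and $0<r_1\le1$ such that, in each chart,
\begin{equation}\label{dec}
\mu(B(x,r)\cap N_{tr}(H))\le Ct^\kappa\mu(B(x,2r))
\end{equation}
for all $x\in B_2\cap\mathrm{supp}\,\mu$, all $r\le r_1$ and $t>0$, and all complex affine hyperplanes $H$. Then \eqref{MA} has a H\"older continuous solution.
\end{corollary}

\begin{proof}
Let $S=\{z\in B(a,r):|f|\le\eps\}$ be a plate which meets $\mathrm{supp}\,\mu$, with $\eps$ small. If $r^2<\eps$, then $S$ has diameter less than $2\sqrt\eps$, and \eqref{dec} at scale $r_1$ gives $\mu(S)\le C\eps^{\kappa/2}$.

Otherwise put $s=\sqrt{\eps r}\le\eps^{1/4}r$, and take a maximal $s$-separated set $\{x_i\}$ in $S\cap\mathrm{supp}\,\mu$. We have $|df|\ge1/2$ and $|D^2f|\le C/r$ on $B(a,3r/2)$. By Taylor's formula, $S\cap B(x_i,s)$ lies within distance $C\eps\le C\eps^{1/4}s$ of a complex hyperplane. The balls $B(x_i,2s)$ have bounded overlap, so \eqref{dec} gives $\mu(S)\le C\eps^{\kappa/4}$. Hence (d) holds.
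\end{proof}

\noindent{\bf Examples.} Let $Y\subset X$ be a compact real submanifold of class $C^1$ which is generic, meaning that no tangent space of $Y$ lies in a complex hyperplane. At each point of $Y$, every unit complex covector has norm at least $c$ on some unit tangent vector. By uniform continuity of the tangent spaces and Fubini's theorem, the volume measure of $Y$ satisfies \eqref{dec} with $\kappa=1$. After normalization it therefore has a H\"older continuous potential. This was proved by Hiep \cite{H} for smooth real hypersurfaces, and by Vu \cite{V} for generic submanifolds of class $C^3$.

Corollary \ref{decay} also applies to fractal measures of arbitrarily small dimension. Consider an irreducible system of contracting similarities of $\mathbb R^{2n}=\C^n$ which satisfies the open set condition. Kleinbock, Lindenstrauss and Weiss \cite{KLW} showed that the Hausdorff measure on its limit set satisfies \eqref{dec}, even for real hyperplanes. Choose the charts of $\PP^n$ so that those meeting the limit set are affine. It follows that this measure, once normalized, has a H\"older continuous Monge-Amp\`ere potential on $\PP^n$.

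\end{document}
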